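# Stability of rarefaction waves of arbitrary strength for the Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar rarefaction wave without vacuum is nonlinearly asymptotically stable for the cutoff Boltzmann equation on $\mathbb R\times\mathbb T^2$. There is no restriction on the strength of the wave or on its temperature ratio. The result covers all hard and soft potentials, and perturbations may be discontinuous and have polynomial velocity tails. We also obtain an algebraic decay rate in time average, and the Euler limit to such waves uniformly in time. The proof combines the large-velocity splitting of Duan, Li and Liu with a corrected relative entropy inequality.

## 1. Introduction

On $\Omega=\mathbb R\times(\mathbb R/\mathbb Z)^2$ consider
$$\mathsf TF:=\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F(0)=F_0\ge0.\tag{1.1}$$
Here $Q=Q^+-Q^-$, where
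$$Q^+(f,g)=\iint Bf(v_*')g(v')\,d\omega\, dv_*,\qquad Q^-(f,g)=\nu[f]\,g,\qquad \nu[f]=\iint Bf(v_*)\,d\omega\, dv_*,$$
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. Let $\vartheta$ be the angle between $\omega\in\mathbb S^2$ and $v-v_*$. We assume
$$B=|v-v_*|^\gamma b(\cos\vartheta),\qquad -3<\gamma\le1,$$
where $b$ is even and continuous, and $0<b(z)\le C|z|$ for $z\neq0$. Solutions are mild: they satisfy (1.1) integrated along characteristics.

Write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\|f\|_k=\sup_{x,v}\langle v\rangle^k|f|$. For a state $U=(\rho,\mathbf u,\theta)$ put
$$M_U=\frac{\rho\, e^{-|v-\mathbf u|^2/2\theta}}{(2\pi\theta)^{3/2}},\qquad h(F|M)=F\log\frac FM-F+M,\qquad H(F|M)=\iint h(F|M)\,dv\,dx.$$

### Previous results

Rarefaction waves of arbitrary strength are stable for the Navier–Stokes equations, by Nishihara, Yang and Zhao [16].

For the Boltzmann equation, Liu, Yang, Yu and Zhao [14] proved stability for hard spheres in one dimension. Xin, Yang and Yu [20] treated soft potentials. Wang and Wang [18] treated hard spheres on $\mathbb R\times\mathbb T^2$, with $H^3_x$ perturbations. These proofs work in $L^2(M_*^{-1}dv)$ for a single global Maxwellian $M_*$, which must be sufficiently close to every state of the wave. In particular they need
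$$\sup\theta<2\inf\theta;\tag{1.2}$$
see [18, Theorem 1.1], and also [6] for the Vlasov–Poisson–Boltzmann system.

The Euler limit to rarefaction waves was proved in the same framework by Xin and Zeng [21]. The results on composite Riemann solutions [13, 19, 4] assume small wave strength. To my knowledge, neither stability nor global existence was known near a rarefaction wave of arbitrary strength.

### Results

An isentropic planar Euler flow has the form $U=(\kappa c^3,ue_1,c^2)$. Here $\kappa>0$ is constant and $W=(u,c)$ solves
$$W_t+\mathcal A(W)W_x=0,\qquad \mathcal A(W)=\begin{pmatrix}u&5c\\ c/3&u\end{pmatrix}.\tag{1.3}$$
A subscript $x$ means $\partial_{x_1}$.

**Definition.** For $A,\tau\ge1$, the class $\mathcal W(A,\tau)$ consists of the Lipschitz flows of this form on $[0,\infty)\times\mathbb R$ such that
$$\kappa,c\in[A^{-1},A],\qquad |u|\le A,\qquad \sqrt{15}\,|c_x|\le u_x,\tag{1.4}$$
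and the total variation of $W_x(t,\cdot)$ is at most $A/(t+\tau)$.

The last inequality in (1.4) says that both Riemann invariants $u\pm\sqrt{15}\,c$ are nondecreasing.

Let $U^R(x_1/t)$ be any Riemann solution without vacuum that consists of a 1-rarefaction, a 3-rarefaction, or both. Its $W$ is continuous and piecewise affine in $x_1/t$, with nondecreasing Riemann invariants. Hence
$$U^R\big(x_1/(t+\tau)\big)\in\mathcal W(A,\tau)\quad\text{for all }\tau\ge1,$$
with $A$ depending only on the end states.

The class also contains the usual smooth single-wave profiles, such as those in [18]. There $W$ is an affine function of a Burgers solution $w$ whose initial slope is unimodal with values in $[0,1/\tau]$. Along characteristics $w_x=w_0'/(1+tw_0')$, so $w_x$ stays unimodal and is at most $1/(t+\tau)$.

**Theorem 1.** *Let $A\ge1$ be arbitrary. There is $k_0=k_0(A,B)$ such that for each $k\ge k_0$ there are $\mathcal E_*\in(0,1)$ and $C$ with the following property. Suppose that $U\in\mathcal W(A,\tau)$, $F_0\ge0$, and*
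$$\mathcal E:=\|F_0-M_{U(0)}\|_k+H(F_0|M_{U(0)})^{1/2}+\tau^{-1/4}\le\mathcal E_*.$$
*Then (1.1) has a global solution $F\ge0$, unique among nonnegative solutions with $\|F(t)\|_k$ locally bounded. It satisfies*
$$\sup_{t\ge0}\Big(\|F(t)-M_{U(t)}\|_k+H(F(t)|M_{U(t)})^{1/2}\Big)\le C\mathcal E,\tag{1.5}$$
$$\lim_{t\to\infty}\|F(t)-M_{U(t)}\|_{k-3}=0,\tag{1.6}$$
$$\int_0^T\|F(t)-M_{U(t)}\|_{k-3}^6\,dt\le C\log(2+T)\qquad(T>0).\tag{1.7}$$

**Corollary 2.** *Let $U^R$ be as above, of any strength, and let $k\ge k_0$.*

*(a) If Theorem 1 applies with $U=U^R(x_1/(t+\tau))$, then $\|F(t)-M_{U^R(x_1/t)}\|_{k-3}\to0$ as $t\to\infty$.*

*(b) Let $\varepsilon>0$ and $w\ge\mathcal E_*^{-4}\varepsilon$. The equation $\mathsf TF^\varepsilon=\varepsilon^{-1}Q(F^\varepsilon,F^\varepsilon)$ with datum $M_{U^R(x_1/w)}$ has a global solution. For all $t>0$,*
$$H\big(F^\varepsilon(t)\,\big|\,M_{U^R(x_1/t)}\big)\le Cw,\qquad \|F^\varepsilon(t)-M_{U^R(x_1/t)}\|_k\le C\big((\varepsilon/w)^{1/4}+w/t\big).$$
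*In particular, $w=\mathcal E_*^{-4}\varepsilon$ gives relative entropy $O(\varepsilon)$ uniformly for $0<t<\infty$.*

The main novelty is the removal of (1.2) and of every other bound on the wave strength. In addition, the perturbation needs no derivatives and no Gaussian decay, and (1.7) gives the rate $(T^{-1}\log T)^{1/6}$ in time average.

As in [18], the data are small perturbations of a slowly varying profile. We make no claim about data containing a large jump.

### Method

Duan, Li and Liu [5], following Caflisch [1], split the nonlocal part of the linearized operator into two pieces. The large-velocity piece is small relative to the collision frequency in a polynomially weighted $L^\infty$ norm. The other piece has bounded velocity support and is handled by $L^2$ theory.

They work near one global Maxwellian. A polynomial weight, however, does not depend on any temperature, so the splitting holds uniformly on every compact set of Maxwellians. We use it to control tails along the whole wave, and in dual form to construct a Chapman–Enskog corrector of polynomial growth.

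The $L^2$ control comes from relative entropy, as in Guo's work near equilibrium [11]. Subtracting a corrector because $\|U_x\|_{L^2}^2\sim t^{-1}$ is not integrable goes back to [14]. Modulated entropy dissipation and square-root fluctuations come from the theory of incompressible limits [8, 17].

## 2. Collision estimates

Constants may depend on $A$, $B$ and the weight exponents, but never on $\tau$ or on time.

Let $\mathcal K_0$ be the set of states $(\kappa c^3,ue_1,c^2)$ with $\kappa,c\in[A^{-1},A]$ and $|u|\le A$. Let $\mathcal K$ be a compact convex neighbourhood of $\mathcal K_0$ in $(0,\infty)\times\mathbb R^3\times(0,\infty)$. There are $\alpha,\nu_0>0$ such that, for $U\in\mathcal K$,
$$M_U+|\nabla_UM_U|\le C\mu,\quad \mu:=e^{-\alpha|v|^2},\qquad \underline\nu:=\nu_0\langle v\rangle^\gamma\le\nu_U:=\nu[M_U]\le C\langle v\rangle^\gamma.$$
We often use
$$\int|v-v_*|^\gamma\langle v_*\rangle^{-5}dv_*\le C\langle v\rangle^\gamma.\tag{2.1}$$
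Set $K_Ug=Q^+(M_U,g)+Q^+(g,M_U)-M_U\nu[g]$, so that
$$Q(M_U+g,M_U+g)=-\nu_Ug+K_Ug+Q(g,g).$$

Parts (i) and (ii) below are versions of [5, Lemmas 2.1–2.2], which draw on Cao [2]. We prove them because uniformity in $U$ is essential.

**Lemma 3.** *There is $j_0\ge16$ such that the following hold for $j\ge j_0$, uniformly in $U\in\mathcal K$.*

*(i) $|Q^\pm(f,g)|\le C_j\,\underline\nu\,\langle v\rangle^{-j}\|f\|_j\|g\|_j$.*

*(ii) There is $R_j$ such that $|K_Ug|\le\frac18\underline\nu\,\langle v\rangle^{-j}\|g\|_j$ for $|v|\ge R_j$.*

*(iii) For all $R,\lambda>0$ there is $N$ such that $|K_Ug(v)|\le\lambda\|g\|_5+N\int_{|\zeta|\le N}|g|\,d\zeta$ for $|v|\le R$.*

*Proof.* We have $B\le CB_0$, where $B_0=|v-v_*|^\gamma|\cos\vartheta|$. Integration against $B_0\,d\omega$ is symmetric under exchange of $v'$ and $v_*'$. Decomposing $v_*-v$ along $\omega$ and $\omega^\perp$ gives Carleman's formula
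$$\iint B_0\Psi(v',v_*')\,d\omega\,dv_*=2\int\frac{d\zeta}{|v-\zeta|}\int_{P}|\zeta-\xi|^{\gamma-1}\Psi(\zeta,\xi)\,dS(\xi).\tag{2.2}$$
Here $P$ is the plane through $v$ orthogonal to $\zeta-v$. On it, $|\zeta-\xi|^2=|\zeta-v|^2+|\xi-v|^2$.

Suppose $|v|\ge1$ and $|\zeta|\le\varrho\langle v\rangle$ with $\varrho\le1/4$. Then $|v-\zeta|\ge\langle v\rangle/4$. The vectors $v$ and $\zeta$ have the same component parallel to $P$, so $d=\operatorname{dist}(0,P)$ satisfies $d^2\ge|v|^2-|\zeta|^2$. Since $\int_P\langle\xi\rangle^{-j}dS=\frac{2\pi}{j-2}(1+d^2)^{1-j/2}$, we get
$$\frac1{|v-\zeta|}\int_P|\zeta-\xi|^{\gamma-1}\langle\xi\rangle^{-j}dS\le\frac Cj(1-\varrho^2)^{-j/2}\langle v\rangle^{\gamma-j},\tag{2.3}$$
with $C$ independent of $j$.

(i) The loss term is covered by (2.1). For the gain term we must bound $\iint B_0\langle v'\rangle^{-j}\langle v_*'\rangle^{-j}$. By symmetry we may restrict to $|v'|\le|v_*'|$, where $\langle v_*\rangle\le\sqrt2\langle v_*'\rangle$. If $|v|\le1$ or $|v'|\ge\langle v\rangle/4$, the product of weights is at most $C_j\langle v\rangle^{-j}\langle v_*\rangle^{-j}$, and (2.1) applies. On the remaining region use (2.2) and (2.3) with $\varrho=1/4$.

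(ii) Both gain terms are bounded by $C\|g\|_j\iint B_0\,\mu(v')\langle v_*'\rangle^{-j}$. By (2.3) with $\varrho=j^{-1/2}$, the region $|v'|\le j^{-1/2}\langle v\rangle$ contributes at most $Cj^{-1}\langle v\rangle^{\gamma-j}\|g\|_j$, with $C$ independent of $j$. Choose $j_0$ so that $C/j_0\le\nu_0/16$.

On the complementary region, $\langle v_*\rangle\le\langle v'\rangle\langle v_*'\rangle$ gives
$$\mu(v')\langle v_*'\rangle^{-j}\le C_je^{-\alpha|v|^2/2j}\langle v_*\rangle^{-j}.$$
This contribution and the term $M_U\nu[g]$ therefore have Gaussian decay in $v$. Now take $R_j$ large.

(iii) In (2.2), put $g$ at $\zeta$ and $\mu$ at $\xi$, and use $|\zeta-\xi|^{\gamma-1}\le(|\zeta-v||\xi-v|)^{(\gamma-1)/2}$. Since $(1-\gamma)/2<2$, the integral $\int_P|\xi-v|^{(\gamma-1)/2}\mu(\xi)\,dS$ is uniformly bounded. Hence
$$|K_Ug(v)|\le C\int\big(|v-\zeta|^{(\gamma-3)/2}+|v-\zeta|^\gamma\big)|g(\zeta)|\,d\zeta.$$
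Both exponents lie in $(-3,1]$. For $|v|\le R$, the regions where $|v-\zeta|$ is small or $|\zeta|$ is large contribute at most $\lambda\|g\|_5$. Elsewhere the kernel is bounded. ∎

Write $\Delta\psi=\psi'+\psi_*'-\psi-\psi_*$, and let $\iiint$ denote integration in $d\omega\,dv_*\,dv$. Define
$$L_U\psi=-\iint BM_U(v_*)\Delta\psi\,d\omega\,dv_*,\qquad |\psi|_U^2=\int\nu_UM_U\psi^2dv.$$
Let $\Pi_U$ be the $|\cdot|_U$-orthogonal projection onto the collision invariants $\operatorname{span}\{1,v,|v|^2\}$. We use the classical coercivity estimate [9, 10, 15]: if $|\psi|_U<\infty$, then
$$\int M_U\psi L_U\psi\,dv=\frac14\iiint BM_UM_{U*}(\Delta\psi)^2\ge c_0|\psi-\Pi_U\psi|_U^2.\tag{2.4}$$
By translation and dilation in $v$, the constant $c_0\in(0,1]$ is uniform on $\mathcal K$.

With $V=(v-\mathbf u)/\sqrt\theta$, put
$$\Phi_1^U=V_1^2-\tfrac13|V|^2,\qquad\Phi_2^U=\tfrac12V_1(|V|^2-5).$$
These functions are orthogonal to the collision invariants in $L^2(M_U\,dv)$.

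**Lemma 4.** *Let $\mathcal X=\{\psi(v):\|\psi\|_{-6}<\infty\}$. There are Lipschitz maps $\mathcal K\ni U\mapsto\phi_i^U\in\mathcal X$ with $L_U\phi_i^U=-\Phi_i^U$, for $i=1,2$.*

*Proof.* Let $S_U=I-\nu_U^{-1}L_U-\Pi_U$. Then
$$S_U\psi+\Pi_U\psi=\frac1{\nu_U}\iint BM_{U*}(\psi'+\psi_*'-\psi_*)=\frac{K_U(M_U\psi)}{\nu_UM_U}.$$
We have $|v'-v_*|=|v-v_*|\sin\vartheta$ and $|v_*'-v_*|=|v-v_*||\cos\vartheta|$. Therefore
$$\langle v'\rangle^6+\langle v_*'\rangle^6\le(\sin^6\vartheta+\cos^6\vartheta)\langle v\rangle^6+C\langle v\rangle^5\langle v_*\rangle^6.$$
It follows that
$$|S_U\psi|\le\big(\varrho+C\langle v\rangle^{-1}\big)\langle v\rangle^6\|\psi\|_{-6},\qquad\varrho=\frac{\int b\,(\sin^6\vartheta+\cos^6\vartheta)\,d\omega}{\int b\,d\omega}<1.$$
Use this for large $v$, and Lemma 3(iii) for bounded $v$. This gives
$$\|S_U\psi\|_{-6}\le\tfrac{1+\varrho}2\|\psi\|_{-6}+C|\psi|_U.$$

For $\lambda\in[0,1]$, the operator $I-\lambda S_U=(1-\lambda)I+\lambda(\nu_U^{-1}L_U+\Pi_U)$ is coercive by (2.4). Thus
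$$c_0|\psi|_U\le|(I-\lambda S_U)\psi|_U\le C\|(I-\lambda S_U)\psi\|_{-6}.$$
The last two estimates give $\|\psi\|_{-6}\le C\|(I-\lambda S_U)\psi\|_{-6}$, uniformly in $\lambda$ and $U$. By the method of continuity, $I-S_U$ has a uniformly bounded inverse on $\mathcal X$.

Since $3-\gamma<6$, we can set $\phi_i^U=-(I-S_U)^{-1}(\nu_U^{-1}\Phi_i^U)$. Applying $\Pi_U$ to the equation for $\phi_i^U$ gives $\Pi_U\phi_i^U=0$. Hence $L_U\phi_i^U=-\Phi_i^U$.

Because $|\nabla_UM_U|\le C\mu$, the map $U\mapsto S_U$ is Lipschitz in operator norm, and $U\mapsto\nu_U^{-1}\Phi_i^U$ is Lipschitz into $\mathcal X$. The resolvent identity shows that $U\mapsto\phi_i^U$ is Lipschitz. ∎

From now on, $k\ge k_0:=\max\{j_0+3,33\}$. Put $|f|_\circ=\|\langle v\rangle^{15}f\|_{L^2_v}$. Using Young's inequality where $|v-v_*|\le1$, and Cauchy–Schwarz elsewhere, we have
$$\iiint B\langle v\rangle^{12}\langle v_*\rangle^{12}|f||g_*|\le C|f|_\circ|g|_\circ.\tag{2.5}$$

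For $z\ge0$,
$$(\sqrt z-1)^2\le z\log z-z+1\le C(1+\log_+z)(\sqrt z-1)^2.$$
So if $0\le F\le C\langle v\rangle^{-k}$ and $U\in\mathcal K$, then
$$h(F|M_U)\le C\langle v\rangle^2(\sqrt F-\sqrt{M_U})^2\le C\langle v\rangle^{2-k},\qquad|F-M_U|_\circ^2\le C\int h(F|M_U)\,dv.\tag{2.6}$$
We also have the identity
$$h(F|M_1)=h(F|M_2)+h(M_2|M_1)+(F-M_2)\log(M_2/M_1).\tag{2.7}$$
For such $F$ and for $U_1,U_2\in\mathcal K$, it gives
$$\int h(F|M_{U_1})\,dv\le C\int h(F|M_{U_2})\,dv+C|U_1-U_2|^2.\tag{2.8}$$

Define
$$q_\pm=\sqrt{F'F_*'}\pm\sqrt{FF_*},\qquad D=D(F)=\iiint Bq_-^2.$$
Let $\widehat M$ be the Maxwellian with the same mass, momentum and energy as $F$.

**Lemma 5.** *Let $F=F(v)\ge0$ satisfy $\|F-M_{U_0}\|_k\le\delta$ for some $U_0\in\mathcal K_0$. If $\delta$ is small enough, then $f=\sqrt F-\sqrt{\widehat M}$ satisfies*
$$\int\langle v\rangle^\gamma f^2dv+|F-\widehat M|_\circ^2\le CD.$$

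*Proof.* For small $\delta$ we have $\widehat M=M_U$ with $U\in\mathcal K$ and $|U-U_0|\le C\delta$. Hence $f^2\le|F-\widehat M|\le C\delta\langle v\rangle^{-k}$. Put $\psi=f/\sqrt{\widehat M}$. Then
$$q_-=(\widehat M\widehat M_*)^{1/2}\Delta\psi+f'f_*'-ff_*.$$
By (2.1),
$$\iiint B(f'f_*')^2=\iiint B(ff_*)^2\le C\delta|\psi|_U^2.$$
Thus (2.4) gives $|\psi-\Pi_U\psi|_U\le C\sqrt D+C\sqrt\delta\,|\psi|_U$.

For $p\in\{1,v_i,|v|^2\}$, the relation $\int(F-\widehat M)p\,dv=0$ gives
$$\Big|\int\widehat M\psi p\,dv\Big|=\frac12\Big|\int f^2p\,dv\Big|\le C\sqrt\delta\,|\psi|_U.$$
These five moments define a norm on the collision invariants. Therefore
$$|\Pi_U\psi|_U\le C|\psi-\Pi_U\psi|_U+C\sqrt\delta\,|\psi|_U.$$
For small $\delta$ we conclude that $\int\nu_Uf^2dv=|\psi|_U^2\le CD$. Finally, $(F-\widehat M)^2\le C\langle v\rangle^{-k}f^2$ and $30-k<\gamma$. ∎

## 3. The smoothed wave

Fix $U\in\mathcal W(A,\tau)$ and write $s=t+\tau$. Let $\Gamma_s(y)=(4\pi s)^{-1/2}e^{-y^2/4s}$, and define
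$$\bar W=(\bar u,\bar c)=\Gamma_s*W(t),\qquad\bar\theta=\bar c^2,\qquad\bar U=(\kappa\bar c^3,\bar ue_1,\bar\theta),\qquad M=M_{\bar U}.$$
Convolution preserves (1.4). Put
$$r=\bar W_t+\mathcal A(\bar W)\bar W_x,\qquad J=|\bar W_x|+|\bar W_t|,\qquad J_2=|\bar W_{xx}|+|\bar W_{tx}|.$$

**Lemma 6.** *We have*
$$\|J\|_{L^1}\le C,\qquad\|J\|_{L^\infty}\le Cs^{-1},\qquad\big\||r|+J^2+J_2\big\|_{L^2}\le Cs^{-5/4},$$
$$\|\bar W-W\|_{L^\infty}\le Cs^{-1/2},\qquad\|\bar W-W\|_{L^2}\le Cs^{-1/4}.$$

*Proof.* By (1.4), $\|W_x\|_{L^1}\le C$. Hence $\|W_x\|_{L^\infty}\le\operatorname{TV}(W_x)\le C/s$. By (1.3), $W_t$ obeys the same three bounds.

We have $\bar W_t=\Gamma_s*W_t+\bar W_{xx}$ and $\|\Gamma_s\|_{L^2}+\|\Gamma_s'\|_{L^2}\le Cs^{-1/4}$. Young's inequality gives the bounds for $J$, $J^2$ and $J_2$. The $L^\infty$ bound for $\bar W-W$ follows from $|W_x|\le C/s$. The $L^2$ bound follows from $\bar W-W=\int_0^s\Gamma_\sigma*W_{xx}\,d\sigma$.

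It remains to bound $r$. Put $W^y=W(t,\cdot-y)$. Since $\mathcal A$ is linear,
$$r=\bar W_{xx}-\frac12\iint\Gamma_s(y)\Gamma_s(z)\,\mathcal A(W^y-W^z)(W_x^y-W_x^z)\,dy\,dz.$$
Here $|W^y-W^z|\le C|y-z|/s$, and
$$\|W_x^y-W_x^z\|_{L^2}^2\le2\|W_x\|_{L^\infty}\operatorname{TV}(W_x)\,|y-z|\le C|y-z|s^{-2}.$$
So the double integral has $L^2$ norm at most $Cs^{3/4-2}$. ∎

Let $V=(v-\bar ue_1)/\bar c$, $a=\bar u_x$ and $\beta=2\bar c_x$. By (1.4),
$$a\ge0,\qquad\beta^2\le\tfrac4{15}a^2.$$
Since $\log M+|V|^2/2$ is constant, direct differentiation gives
$$\mathsf T\log M=\Phi+\frac{r_1V_1+r_2|V|^2}{\bar c},\qquad\frac{\mathsf T\bar\theta}{\bar\theta}=\Theta+\frac{2r_2}{\bar c},\tag{3.1}$$
where
$$\Phi=a\Phi_1^{\bar U}+\beta\Phi_2^{\bar U},\qquad\Theta=-\tfrac23a+\beta V_1.$$
Define the corrector $\phi=a\phi_1^{\bar U}+\beta\phi_2^{\bar U}$. By Lemma 4, $L_{\bar U}\phi=-\Phi$ and
$$|\phi|\le CJ\langle v\rangle^6,\qquad|\Delta\phi|\le CJ\langle v\rangle^6\langle v_*\rangle^6,\qquad|\mathsf T(\bar\theta\phi)|\le C(J^2+J_2)\langle v\rangle^7.\tag{3.2}$$

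The next lemma is the sign property behind the stability of rarefactions in gas dynamics; compare [3, 7].

**Lemma 7.** *If $\widehat M$ is a Maxwellian whose state is sufficiently close to $\bar U$, then*
$$\int\big[\Theta\,h(\widehat M|M)-\widehat M\Phi\big]dv\le0.$$

*Proof.* Let $(\rho,\mathbf u,\theta)$ be the state of $\widehat M$. Put
$$p=(\mathbf u-\bar ue_1)/\bar c,\qquad y=\log(\theta/\bar\theta),\qquad z=\log(\kappa\bar c^3/\rho),\qquad E(y)=e^y-1-y.$$
Gaussian integration gives
$$\int h(\widehat M|M)=\rho\big[\tfrac12|p|^2+\tfrac32E(y)+E(z)\big],\qquad\int\widehat M\Phi_1^{\bar U}=\rho\big[p_1^2-\tfrac13|p|^2\big],$$
$$\int\widehat M\Phi_2^{\bar U}=\rho p_1\big[\tfrac12|p|^2+\tfrac52(e^y-1)\big],\qquad\int V_1h(\widehat M|M)=\int\widehat M\Phi_2^{\bar U}-\rho p_1\big(\tfrac32y+z\big).$$
The integral in the lemma therefore equals
$$-\rho\Big\{a\big[p_1^2+E(y)+\tfrac23E(z)\big]+\beta p_1\big(\tfrac32y+z\big)\Big\}.$$
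Let $Z=y^2/2+z^2/3$. By Cauchy–Schwarz, $(\frac32y+z)^2\le\frac{15}2Z$. Hence
$$\big|\beta p_1(\tfrac32y+z)\big|\le\sqrt2\,a|p_1|\sqrt Z\le a(p_1^2+Z/2).$$
Finally, $E(y)+\frac23E(z)\ge Z/2$ when $|y|,|z|\le1$. ∎

## 4. The entropy estimate

In this section and the next, $F=M+g\ge0$ is a solution on $[0,T]$ with
$$\sup_{0\le t\le T}\|g(t)\|_k\le\delta.\tag{4.1}$$

We cannot expect the dissipation $D$ to be integrable in time, because the wave itself dissipates at rate $1/s$. We use instead
$$\widetilde D=\iiint B\big(q_--\tfrac14q_+\Delta\phi\big)^2.$$
Since $q_+^2\le2(F'F_*'+FF_*)$, estimates (2.5) and (3.2) give
$$\frac1{16}\iiint Bq_+^2(\Delta\phi)^2\le\frac14\iiint BFF_*(\Delta\phi)^2\le CJ^2,\qquad D\le2\widetilde D+CJ^2.\tag{4.2}$$

**Proposition 8.** *If $\delta$ and $1/\tau$ are small enough, independently of $T$, then*
$$\sup_{0\le t\le T}H(F(t)|M(t))+\int_0^T\!\!\int_\Omega\widetilde D\,dx\,dt\le C\big(H(F_0|M(0))+\tau^{-1/2}\big).$$

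*Proof.* Write $h=h(F|M)$, $\eta(t,x)=\int h\,dv$, $Q=Q(F,F)$ and $G=F-\widehat M$. The difference between the states of $\widehat M$ and $M$ is controlled by moments of $g$. So (2.6) and Lemma 5 give
$$\eta\le C,\qquad|g|_\circ+\|\widehat M-M\|_k+\|\log(\widehat M/M)\|_{-2}\le C\sqrt\eta,\qquad|G|_\circ\le C\sqrt D.\tag{4.3}$$
These norms are taken in $v$, at fixed $(t,x)$.

*Step 1: the corrected entropy balance.* The local entropy inequality is
$$\int\mathsf T(F\log F-F)\,dv\le-D.\tag{4.4}$$
We use it, and the balances below, integrated between two times against nonnegative Lipschitz weights that decay exponentially in $x_1$ together with their derivatives.

To justify (4.4), apply the chain rule along characteristics to $F_\lambda=F+\lambda\mu$, with $0<\lambda<1$. We have $|\log F_\lambda|\le C(|\log\lambda|+\langle v\rangle^2)$. Lemma 3(i) gives $Q-Q(F_\lambda,F_\lambda)=O(\lambda\langle v\rangle^{1-k})$. The usual symmetrization and the inequality $(y-z)\log(y/z)\ge4(\sqrt y-\sqrt z)^2$ then give
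$$\int Q\log F_\lambda\,dv\le-D(F_\lambda)+C\lambda(1+|\log\lambda|).$$
Dominated convergence as $\lambda\to0$ proves (4.4).

Set
$$\mathsf e=\bar\theta\int(h-g\phi)\,dv,\qquad\mathbf j=\bar\theta\int v\,(h-g\phi)\,dv.$$
We have $h=(F\log F-F)-F\log M+M$ and
$$\int\mathsf T(M-F\log M)\,dv=-\int g\,\mathsf T\log M\,dv,\qquad \mathsf Tg=Q-M\,\mathsf T\log M.$$
Using (3.1), (3.2), (4.3) and (4.4), we obtain
$$\partial_t\mathsf e+\nabla_x\cdot\mathbf j\le\bar\theta\,\mathcal I+C(|r|+J^2+J_2)\sqrt\eta+CJ|r|,\tag{4.5}$$
where
$$\mathcal I=-D+\int\big(\Theta h-g\Phi-Q\phi+M\Phi\phi\big)\,dv.$$

*Step 2: completing the square.* Define the symmetric form $\mathcal B(f_1,f_2)=\frac12\iiint Bf_1f_{2*}\Delta\phi$. The weak form of $Q$ is
$$\int Q\phi\,dv=\mathcal B(F,F)=-\frac14\iiint Bq_-q_+\Delta\phi.$$
Since $\mathcal B(M,M)=0$ and $L_{\bar U}\phi=-\Phi$,
$$\int Q\phi\,dv=\int g\Phi\,dv+\mathcal B(g,g),\qquad\int M\Phi\phi\,dv=-\frac14\iiint BMM_*(\Delta\phi)^2.\tag{4.6}$$
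Expanding $\widetilde D$ and using (4.2) gives
$$\widetilde D\le D+2\int Q\phi\,dv+\frac14\iiint BFF_*(\Delta\phi)^2.$$
Put
$$\mathcal P(F)=\mathcal B(F-M,F-M)+\int\Theta\,h(F|M)\,dv.$$
Combining these relations with (2.5), we find
$$\mathcal I\le-\widetilde D+\mathcal P(F)+\frac14\iiint B(FF_*-MM_*)(\Delta\phi)^2\le-\widetilde D+\mathcal P(F)+CJ^2\sqrt\eta.\tag{4.7}$$
The source of size $J^2$, which would not be integrable in space and time, has cancelled.

*Step 3: the term $\mathcal P(F)$.* The first identity in (4.6) also holds with $\widehat M$ in place of $F$, and then its left side vanishes. Since $\int M\Phi\,dv=0$, Lemma 7 says exactly that $\mathcal P(\widehat M)\le0$. By (2.7),
$$\mathcal P(F)-\mathcal P(\widehat M)=\mathcal B(G,g+\widehat M-M)+\int\Theta\,G\log\frac{\widehat M}M\,dv+\int\Theta\,h(F|\widehat M)\,dv.$$
By (2.5), (4.3) and (4.2), the first two terms are at most
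$$CJ\sqrt{\eta D}\le\tfrac14\widetilde D+CJ^2\sqrt\eta.$$

By (2.6), the last term is at most $CJ\int\langle v\rangle^3f^2dv$, where $f=\sqrt F-\sqrt{\widehat M}$. Split this integral at $\langle v\rangle=s^{1/12}$. Below the threshold, $\langle v\rangle^3\le s^{1/2}\langle v\rangle^\gamma$ and Lemma 5 applies. Above it, use $f^2\le C\langle v\rangle^{-k}$. Since $J\le C/s$, the last term is at most
$$CJ\big(s^{1/2}D+s^{-(k-6)/12}\big)\le Cs^{-1/2}\widetilde D+CJs^{-3/2}.$$

For large $\tau$, (4.5) and (4.7) now yield
$$\partial_t\mathsf e+\nabla_x\cdot\mathbf j+\tfrac12\bar\theta\widetilde D\le C(|r|+J^2+J_2)\sqrt\eta+CJ(|r|+s^{-3/2}).\tag{4.8}$$

*Step 4: integration.* Let $\chi=e^{-|x_1|/\Lambda}$ with $\Lambda\ge1$, and put $S=\sup_{t\le T}\int\chi\eta\,dx$. This is finite because $\eta\le C$.

From $|\int g\phi\,dv|\le CJ\sqrt\eta$ we get
$$C^{-1}\eta-CJ^2\le\mathsf e\le C(\eta+J^2).$$
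Splitting at $|v|=\sqrt\Lambda$ and using (2.6) gives $|\mathbf j|\le C(\sqrt\Lambda\,\eta+\Lambda^{-1}+J)$. Consequently
$$\int|\nabla\chi||\mathbf j|\,dx\le C(\Lambda^{-1/2}S+\Lambda^{-1}).$$
By Lemma 6, $\int J^2dx\le C/s$, and the right side of (4.8) has integral against $\chi$ at most $Cs^{-5/4}\sqrt S+Cs^{-3/2}$. Integrating in time, we obtain
$$S+\int_0^T\!\!\int\chi\widetilde D\le C\Big(H(F_0|M(0))+\tau^{-1/2}+\tau^{-1/4}\sqrt S+T\Lambda^{-1/2}S+T\Lambda^{-1}\Big).$$
For large $\Lambda$, Young's inequality lets us absorb the terms containing $S$. Let $\Lambda\to\infty$ and use monotone convergence. ∎

## 5. The pointwise estimate

For a function $f\ge0$ of time, define the one-sided maximal function
$$f^\sharp(t)=\sup_{\sigma>0}\frac1\sigma\int_{(t-\sigma)_+}^tf.$$
The kernel $\lambda e^{-\lambda\sigma}$ is decreasing with integral one. Hence
$$\int_0^t\lambda e^{-\lambda\sigma}f(t-\sigma)\,d\sigma\le f^\sharp(t)\qquad\text{for every }\lambda>0.\tag{5.1}$$
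The uniformity in $\lambda$ lets us treat hard and soft potentials together.

Let $[f]$ denote any one of
$$\sup_{[0,T]}f,\qquad\|f\|_{L^6(0,T)},\qquad\limsup_{t\to\infty}f(t).$$
The last is used only when (4.1) holds for all time. Each is monotone and sublinear. For bounded $f$, each satisfies $[f^\sharp]\le2[f]$. For $L^6$ this follows from the Hardy–Littlewood inequality $\|f^\sharp\|_{L^p}\le\frac p{p-1}\|f\|_{L^p}$ [12]. The other two cases are immediate.

**Proposition 9.** *There are $N$ and $C$ such that the following holds if $\delta$ is small enough. For $j\in\{k,k-3\}$ put*
$$X(t)=\|g(t)\|_j,\qquad Y(t)=\|e^{-\underline\nu t}g(0)\|_j+\frac1{t+\tau},\qquad\ell(t)=\sup_{y\in\mathbb R}\int_{|x_1-y|\le1}\int_{|v|\le N}|g|\,dv\,dx.$$
*Then $[X]\le C([Y]+[\ell])$.*

*Proof.* It suffices to treat each $j$ separately and take the larger $N$. The equation for $g$ is
$$\mathsf Tg+\nu_{\bar U}g=K_{\bar U}g+Q(g,g)-\mathsf TM.$$
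Therefore
$$|g(t,x,v)|\le e^{-\underline\nu t}|g(0,x-tv,v)|+\int_0^te^{-\underline\nu\sigma}\big(|K_{\bar U}g|+|Q(g,g)|+|\mathsf TM|\big)(t-\sigma,x-\sigma v,v)\,d\sigma.\tag{5.2}$$
Lemmas 3(i) and 6 give
$$|Q(g,g)|+|\mathsf TM|\le C\underline\nu\,\langle v\rangle^{-j}(\delta X+Y).$$
By Lemma 3(ii) and (iii), there is $N_1$ such that, for all $v$,
$$\langle v\rangle^j|K_{\bar U}g|\le\underline\nu\,\big(\tfrac18X+N_1m\big),\qquad m(t):=\sup_x\int_{|v|\le N_1}|g|\,dv.$$
Inserting these bounds in (5.2) and using (5.1), we get
$$[X]\le\big(\tfrac14+C\delta\big)[X]+C[Y]+2N_1[m].\tag{5.3}$$

To estimate $m$, fix $\lambda\in(0,1)$. By Lemma 3(iii), there is $N$ such that
$$|K_{\bar U}g|\le\lambda X+NZ\quad\text{for }|v|\le N_1,\qquad Z(t,x):=\int_{|\zeta|\le N}|g|\,d\zeta.$$
Integrate (5.2) over $|v|\le N_1$. With constants $c_1,C_1>0$ independent of $\lambda$ and $N$, this gives
$$m\le C_1\big(Y+Y^\sharp+(\lambda+\delta)X^\sharp\big)+N\int_0^te^{-c_1\sigma}\sup_x\int_{|v|\le N_1}Z(t-\sigma,x-\sigma v)\,dv\,d\sigma.$$

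The inner integral is at most $C_1X(t-\sigma)$. It is also at most $C_1(1+\sigma^{-3})\ell(t-\sigma)$. Indeed, the substitution $y=x-\sigma v$ produces the factor $\sigma^{-3}$, and the image ball is covered by $C_1(1+\sigma^3)$ unit cubes.

Use the first bound for $\sigma\le\lambda/N$ and the second for $\sigma>\lambda/N$. After enlarging $C_1$, we obtain
$$[m]\le C_1(\lambda+\delta)[X]+C_\lambda([Y]+[\ell]).$$
Insert this in (5.3), and take $\lambda$ and $\delta$ small. Since $[X]<\infty$, the proposition follows. ∎

## 6. Proofs of the main results

### Local existence and positivity

Let $j\in\{k,k-3\}$, and let $F(t_0)\ge0$ be given. Consider the modified equation
$$\mathsf TF+\nu[F]F=Q^+(F_+,F_+).\tag{6.1}$$
With $\hat g=\max\{g,-M\}$, it reads
$$\mathsf Tg+\nu_{\bar U}g=K_{\bar U}\hat g+M\nu[\hat g-g]+Q^+(\hat g,\hat g)-g\,\nu[g]-\mathsf TM.$$
The map $g\mapsto\hat g$ is pointwise 1-Lipschitz and fixes $0$.

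Consider the associated Duhamel map on the ball $\sup_{[t_0,t_0+T_*]}\|g\|_j\le\delta$. By Lemma 3, its Lipschitz constant is at most $\frac18+CT_*+C\delta$. The image of $0$ has norm at most $\|g(t_0)\|_j+CT_*/\tau$.

Fix $\delta$ and $T_*$ small, independently of $t_0$ and $\tau$, with $\delta$ also small enough for Propositions 8 and 9. If $\|g(t_0)\|_j+1/\tau\le\delta/2$, there is a unique fixed point in the ball, and
$$\sup_{[t_0,t_0+T_*]}\|g\|_j\le2\big(\|g(t_0)\|_j+1/\tau\big).\tag{6.2}$$
Integrating (6.1) along characteristics shows that $F\ge0$. Hence $F$ solves (1.1).

### Global existence and (1.5)

By Lemma 6 and (2.8),
$$\|g(0)\|_k+H(F_0|M(0))^{1/2}\le C\mathcal E.$$
By (2.6), $\ell\le CH(F|M)^{1/2}$. So whenever (4.1) holds, Propositions 8 and 9 give
$$\sup_{[0,T]}\big(\|g\|_k+H(F|M)^{1/2}\big)+\Big(\int_0^T\!\!\int_\Omega\widetilde D\Big)^{1/2}\le C_*\mathcal E,\tag{6.3}$$
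with $C_*$ independent of $T$.

Take $\mathcal E_*$ so small that $2(C_*+1)\mathcal E_*\le\delta$ and that $\tau\ge\mathcal E_*^{-4}$ is large enough for Proposition 8. If (6.3) holds on $[0,T]$, then (6.2) extends the solution to $[0,T+T_*]$ with (4.1). Thus (6.3) holds on the longer interval. By induction the solution is global, and (6.3) holds for all $T$. Lemma 6 and (2.8) give (1.5).

### Uniqueness

Let $F_1\ge0$ be another solution with $\|F_1(t)\|_k$ locally bounded. By Lemma 3(i) and the mild formulation, $t\mapsto\|F_1(t)-F(t)\|_{k-3}$ is continuous. Suppose it vanishes at $t_0$. Since $\|g\|_k\le\delta/2$, both solutions lie in the contraction ball with $j=k-3$ for a short time after $t_0$. They therefore coincide for that time. Continuation gives $F_1=F$.

### Proof of (1.6) and (1.7)

Put $d(t)^2=\int_\Omega D\,dx+1/s$. By (4.2) and Lemma 6, $d^2\le2\int_\Omega\widetilde D\,dx+C/s$. So (6.3) gives
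$$\int_0^Td^2\,dt\le C\log(2+T),\qquad\lim_{t\to\infty}\int_{t-2\Lambda}^td=0\quad\text{for each fixed }\Lambda.\tag{6.4}$$

By Cauchy–Schwarz and Lemma 3(i),
$$|Q(F,F)|^2\le\iint Bq_+^2\,d\omega\,dv_*\iint Bq_-^2\,d\omega\,dv_*\le C\iint Bq_-^2\,d\omega\,dv_*.$$
Also $\|\mathsf TM\|_{L^2_{x,v}}\le Cs^{-1/2}$. Hence $\|\mathsf Tg\|_{L^2_{x,v}}\le Cd$, and
$$\|g(t,x,v)-g(t-\sigma,x-\sigma v,v)\|_{L^2_{x,v}}\le C\int_{t-\sigma}^td.$$

By (4.3), $|g|\le|G|+C\sqrt\eta$ and $\|G\|_{L^2_{x,v}}\le Cd$. The function $\eta$ does not depend on $v$, so it disperses under free transport. For $\sigma\ge1$, a ball of radius $N\sigma$ in $\mathbb R^3$ projects to $\Omega$ with multiplicity at most $C\sigma^2$. Since $\int_\Omega\eta\,dx\le C$,
$$\int_{|v|\le N}\sqrt{\eta(t-\sigma,x-\sigma v)}\,dv\le C(\sigma^{-3}\sigma^2)^{1/2}=C\sigma^{-1/2}.$$
Consequently, for $1\le\sigma\le t$,
$$\ell(t)\le C\Big(\sigma^{-1/2}+d(t-\sigma)+\int_{t-\sigma}^td\Big).$$
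Averaging over $\sigma\in[\Lambda,2\Lambda]$ gives, for $1\le\Lambda\le t/2$,
$$\ell(t)\le C\Big(\Lambda^{-1/2}+\int_{t-2\Lambda}^td\Big)\le C\big(\Lambda^{-1/2}+\Lambda\,d^\sharp(t)\big).\tag{6.5}$$
In the first inequality let $t\to\infty$ and then $\Lambda\to\infty$. By (6.4), $\ell(t)\to0$.

Next choose $\Lambda=\min\{d^\sharp(t)^{-2/3},t/2\}$ in (6.5). If this number is below $1$, use $\ell\le C$ instead. In both cases,
$$\ell(t)\le C\,d^\sharp(t)^{1/3}+C(1+t)^{-1/2}.$$
The maximal inequality in $L^2$ and (6.4) give $\int_0^T\ell^6\,dt\le C\log(2+T)$.

Finally take $j=k-3$ in Proposition 9. Since $\underline\nu\ge\nu_0\langle v\rangle^{-3}$, we have $\langle v\rangle^{-3}e^{-\underline\nu t}\le C/(1+t)$. Thus $Y\le C/(1+t)$. The $\limsup$ and $L^6$ versions of the proposition give (1.6) and (1.7) with $M$ in place of $M_U$. By Lemma 6, $\|M-M_U\|_k\le Cs^{-1/2}$. This completes the proof of Theorem 1. ∎

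### Proof of Corollary 2

The profile $U^R$ is Lipschitz and is constant on each side of a bounded interval. Hence, for $t,w>0$,
$$\Big|U^R\Big(\frac{x_1}{t+w}\Big)-U^R\Big(\frac{x_1}t\Big)\Big|\le\frac{Cw}{t+w}\,\mathbf 1_{\{|x_1|\le C(t+w)\}}.\tag{6.6}$$
Part (a) follows from (1.6) and (6.6) with $w=\tau$.

For (b), apply Theorem 1 with $\tau=w/\varepsilon$ and $F_0=M_{U^R(x_1/\tau)}$. Then $\mathcal E=(\varepsilon/w)^{1/4}\le\mathcal E_*$. By uniqueness, $F$ is independent of $x_2$ and $x_3$. So $F^\varepsilon(t,x_1,v)=F(t/\varepsilon,x_1/\varepsilon,v)$ solves the scaled problem. By (1.5),
$$\|F^\varepsilon(t)-M_{U^R(x_1/(t+w))}\|_k\le C(\varepsilon/w)^{1/4},\qquad H\big(F^\varepsilon(t)\,\big|\,M_{U^R(x_1/(t+w))}\big)\le C\varepsilon.$$
The right side of (6.6) is at most $Cw/t$, and its squared $L^2$ norm is at most $Cw$. Together with (2.8), this proves both estimates. ∎
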